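\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Sy}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\w}{\mathbf w}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Imag}{Im}

\title[Dispersive estimates without spectral assumptions]{Dispersive estimates in $\R^3$ for Kato potentials without spectral assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
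We determine the $L^p\to L^{p'}$ decay of $e^{-itH}P_c$, where $H=-\Delta+V$ on $\R^3$, for every real $V$ in the scaling-critical Kato class $\K_0\supset L^{3/2,1}$. No weight and no spectral hypothesis is imposed. After an operator of rank $n\le4$ is subtracted, the evolution decays like $t^{-3/2}$ from $L^1$ to $L^\infty$. The number $n$ is determined by the zero energy states and is optimal. We also prove that $H$ has no positive eigenvalues.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Classification of exceptional Hamiltonians}
Let $\K$ be the space of functions on $\R^3$ with finite global Kato norm
\[
\|V\|_\K=\sup_{x}\int\frac{|V(y)|}{|x-y|}\,dy,
\]
and let $\K_0$ be the closure of $C_c^\infty$ in $\K$. The norm is invariant under $V\mapsto r^2V(r\,\cdot)$, and $\K_0$ contains the Lorentz space $L^{3/2,1}$.

Throughout, $V\in\K_0$ is real-valued. The form sum $H=-\Delta+V$ is then self-adjoint, with essential spectrum $[0,\infty)$. We set $P_c=\chi_{(0,\infty)}(H)$. By Theorem \ref{thm:positive} below, this is the projection onto the absolutely continuous subspace.

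We parametrize resolvents by the square root of the energy:
\[
R_0(\lambda)f=G_\lambda*f,\qquad G_\lambda(x)=\frac{e^{i\lambda|x|}}{4\pi|x|},\qquad \Imag\lambda\ge0.
\]
The zero energy states form a finite-dimensional space, which we filter by the rate of decay:
\[
\M=\{\phi\in L^\infty:\phi+R_0(0)V\phi=0\},\qquad \M_\ell=\M\cap\la x\ra^{-1-\ell}L^\infty .
\]
Lemma \ref{lem:zero} shows that $\M_0=\M$, that $\M_1$ is the eigenspace $\E=\ker H$, and that
\[
\E=\Big\{\phi\in\M:\int V\phi\,dx=0\Big\},\qquad \M_2=\Big\{\phi\in\E:\int xV\phi\,dx=0\Big\}.
\]
Elements of $\M\setminus\E$ are called resonances. In the terminology of \cite{JeKa,Yaj1}, $H$ is generic if $\M=\{0\}$. Otherwise it is exceptional of the first, second or third kind, according as it has only resonances, only eigenfunctions, or both at zero energy. The decay of the evolution is governed by the number
\[
n=\dim(\M/\M_2)\in\{0,1,2,3,4\}.
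\]
In particular, $n=0$ exactly when every zero energy state is $O(|x|^{-3})$.

\subsection{Main result}
If $H$ has a resonance, the \emph{canonical resonance} is the unique $\varphi\in\M$ such that
\[
\int V\varphi=\sqrt{4\pi},\qquad \int V\varphi\;\big(|\cdot|*(V\psi)\big)=0\quad\text{for all }\psi\in\E.
\]
If there is no resonance, put $\varphi=0$. With $(\psi_j)$ a real orthonormal basis of $\E$, define
\[
\w(x)=\sum_j\psi_j(x)\int yV(y)\psi_j(y)\,dy\in\R^3,\qquad
B(x,y)=\varphi(x)\varphi(y)+\frac{\w(x)\cdot\w(y)}{12\pi}.
\]
The kernel $B$ is nonnegative definite and has rank $n$.

We consider $t>0$, since negative times follow by conjugation. Put $c_t=e^{-i\pi/4}(\pi t)^{-1/2}$. A family of operators $Z(t)$ has \emph{free decay on $L^p$} if
\[
\|Z(t)\|_{L^p\to L^{p'}}\les t^{-\frac32(\frac1p-\frac1{p'})}\quad\text{for all }t>0,\qquad \frac1p+\frac1{p'}=1.
\]

\begin{theorem}[Main result]\label{thm:main}
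Let $V\in\K_0$ be real-valued.

\emph{(a)} The kernel of the evolution satisfies
\begin{equation}\label{eq:pointwise}
|e^{-itH}P_c(x,y)|\les t^{-3/2}+t^{-1/2}\la x\ra^{-1}\la y\ra^{-1}.
\end{equation}
Moreover $\|e^{-itH}P_c\|_{L^{3/2,1}\to L^{3,\infty}}\les t^{-1/2}$, and $e^{-itH}P_c$ has free decay on $L^p$ for $3/2<p\le2$.

\emph{(b)} There are functions $\zeta_1,\dots,\zeta_n$ with $|\zeta_j(t,x)|\les\la x\ra^{-1}$ such that
\[
e^{-itH}P_c=c_t\sum_{j=1}^n\zeta_j(t)\otimes\zeta_j(t)+Z(t),
\]
where $Z(t)$ has free decay on $L^p$ for $1\le p<3/2$. As $t\to\infty$, the kernel $\sum_j\zeta_j(t,x)\zeta_j(t,y)$ converges uniformly to $B(x,y)$.

The rank is optimal: if each $F(t)$ has rank less than $n$, then $\|e^{-itH}P_c-F(t)\|_{L^1\to L^\infty}\gtrsim t^{-1/2}$ for large $t$.

\emph{(c)} If $n=0$, then $e^{-itH}P_c$ has free decay on $L^p$ for all $1\le p\le2$. If $n\ge1$, free decay fails for every $1\le p\le3/2$. In that case, for $1\le p<3/2$ and large $t$, the $L^p\to L^{p'}$ norm is comparable to $t^{-1/2}$.
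\end{theorem}

The functions $\zeta_j$ are constructed from the resolvent and are not given in closed form. With more decay of $V$ the slowly decaying part becomes explicit. Let
\[
\kappa_t(x)=\int_0^1e^{i\theta^2|x|^2/4t}\,d\theta .
\]

\begin{theorem}\label{thm:explicit}
Suppose in addition that $\la x\ra^2V\in\K$, and let $F(t)$ have the kernel
\[
c_t\Big(e^{i\frac{|x|^2+|y|^2}{4t}}\varphi(x)\varphi(y)+\frac{\w(x)\cdot\w(y)}{12\pi}
-\frac{\nabla\kappa_t(x)\cdot\w(y)+\w(x)\cdot\nabla\kappa_t(y)}{4\pi}\Big).
\]
Then $e^{-itH}P_c-F(t)$ has free decay on $L^p$ for $1\le p<3/2$. The exponent $2$ in the weight cannot be replaced by any smaller number.
\end{theorem}

No hypothesis at positive energies is needed, because of the following result.

\begin{theorem}\label{thm:positive}
Let $V\in\K_0$ be real-valued. Then $I+R_0(\lambda)V$ is invertible on $L^\infty$ for every $\lambda\in\R\setminus\{0\}$, and the spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous.
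\end{theorem}

\subsection{History of the problem}
Local decay in the presence of threshold states was studied by Rauch \cite{Rau}, Jensen--Kato \cite{JeKa} and Murata \cite{Mur}. For rapidly decaying potentials, the leading term $c_tB$ appears in \cite{JeKa}.

For generic Hamiltonians, the $L^1\to L^\infty$ estimate goes back to Journ\'e--Soffer--Sogge \cite{JSS}. Rodnianski--Schlag \cite{RoSc} proved it when $\|V\|_\K<4\pi$. Beceanu--Goldberg \cite{BeGo1} proved it for $V\in\K_0$, assuming that there are no eigenvalues or resonances in $[0,\infty)$.

For exceptional Hamiltonians, Erdo\u gan--Schlag \cite{ErSc} and Yajima \cite{Yaj1} obtained $L^1\to L^\infty$ expansions under strong polynomial decay of $V$. The closest earlier work is that of Beceanu \cite{Bec2}, who weakened these assumptions. The table compares his hypotheses with ours.
\begin{center}\small
\begin{tabular}{l|c|c|c}
 & \cite{Bec2}, first kind & \cite{Bec2}, other kinds & here, $V\in\K_0$\\ \hline
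free decay for $p>3/2$ & $V\in L^{3/2,1}$ & $\la x\ra^2V\in L^{3/2,1}$ & no weight\\
finite rank $+\,O(t^{-3/2})$ & $\la x\ra^2V\in L^{3/2,1}$ & $\la x\ra^4V\in L^{3/2,1}$ & no weight\\
explicit expansion & $\la x\ra^2V\in L^{3/2,1}$ & $\la x\ra^4V\in L^{3/2,1}$ & $\la x\ra^2V\in\K$
\end{tabular}
\end{center}
The weights in \cite{Bec2} were expected there to be optimal. Theorems \ref{thm:main} and \ref{thm:explicit} show that only the weight $\la x\ra^2$ for the explicit expansion is needed. Our $F(t)$ corresponds to the operator $R(t)+S(t)$ of \cite{Yaj1,Bec2}. For the terms containing $\nabla\kappa_t$, our computation gives twice the coefficient printed in \cite{Bec2}.

Goldberg \cite{Gol} proved the $t^{-3/2}$ bound for $V\in L^{3/2-\epsilon}\cap L^{3/2+\epsilon}$ when $\M\subset L^1$, a condition that implies $n=0$. For rapidly decaying $V$, the role of the first moments of $V\phi$ is visible in the expansions of \cite{JeKa,Yaj1}; see \cite{GoGr} for higher odd dimensions. The same moments govern the $L^p$ bounds for wave operators, $3\le p<\infty$ \cite{Yaj2}. Cheng--Miao--Yao \cite{CMY} recently showed, for $|V|\les\la x\ra^{-7-}$, that the $L^\infty$ bound for wave operators also requires the harmonic second moments to vanish. By Theorem \ref{thm:main}, the dispersive estimate does not.

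Positive eigenvalues were excluded for $V\in L^{3/2}$ by Ionescu--Jerison \cite{IoJe}, and for larger classes by Koch--Tataru \cite{KoTa}. For $\K_0$ their absence is a hypothesis in \cite{BeGo1,BeGo2}, and Theorem \ref{thm:positive} appears to be new. Its proof uses power weights, as in \cite{IoJe}, and extends Sawyer's pointwise estimate for the Laplacian \cite{Saw} to the Helmholtz operator. The extension rests on the classical integral representation of axially symmetric solutions; see Henrici \cite{Hen}.

The use of Wiener algebras and the local inversion in Lemma \ref{lem:inverse} are taken from \cite{Bec1,BeGo1,Bec2}. The finite-rank regularization and the block inversion at zero are variants of the methods of \cite{JeNe,Yaj1}. What removes the weights is that the vanishing moments of $V\phi$ are used in both variables of each matrix element. Every integral that remains is controlled by the Kato norm.

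\section{Proof of the statements}

\subsection{Notations}
We write $\la f_1,f_2\ra=\int f_1f_2$, without conjugation, and $f_1\otimes f_2$ for the operator with kernel $f_1(x)f_2(y)$. Transposes refer to this pairing. The Fourier transform is $\widehat f(\xi)=\int e^{-ix\xi}f(x)\,dx$. Implicit constants may depend on $V$ and $p$.

Since $\la x\ra\le\la y\ra+|x-y|$, we have
\begin{equation}\label{eq:3G}
\int\frac{|V(y)|}{\la y\ra}\,dy\le\|V\|_\K,\qquad
\int\frac{|V(y)|}{\la y\ra|x-y|}\,dy\le\frac{2\|V\|_\K}{\la x\ra}.
\end{equation}
The next two facts are clear for $V\in C_c^\infty$ and pass to $\K_0$ by density. First, for $0<\rho_*\le\infty$,
\begin{equation}\label{eq:shell}
\|\chi_{\{\rho<|x|<\rho_*\}}V\|_\K\to0\quad\text{as }\rho\uparrow\rho_*.
\end{equation}
Second, $x\mapsto G_\lambda(x-\cdot)V$ belongs to $C_0(\R^3;L^1)$ and depends continuously on $\lambda$ in the closed upper half-plane. Hence $R_0(\lambda)V$ is a norm limit, on $L^\infty$, of finite sums of operators $f_1\otimes f_2$ with $f_1\in C_0$ and $f_2\in L^1$. In particular it is compact.

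\subsection{Auxiliary results}

\begin{lemma}\label{lem:gain}
Let $v\ge0$ be bounded, and suppose that
\[
v(x)\le C_1\la x\ra^{-1}+C_1\int\frac{|V(y)|v(y)}{|x-y|}\,dy .
\]
Then $v\les\la x\ra^{-1}$.
\end{lemma}

\begin{proof}
Let $\omega(x)=\min(\la x\ra,L)$, so that $\omega(x)/\omega(y)\le1+|x-y|/|y|$. By \eqref{eq:shell}, choose $\rho$ with $2C_1\|\chi_{\{|y|>\rho\}}V\|_\K\le1/2$. Then
\[
\|\omega v\|_\infty\le C_1+\tfrac12\|\omega v\|_\infty+2C_1\la\rho\ra\|V\|_\K\|v\|_\infty .
\]
Absorb the second term and let $L\to\infty$.
\end{proof}

\begin{lemma}\label{lem:zero}
\emph{(i)} We have $\M=\M_0$. For $\ell=1,2$, a function $\phi\in\M_{\ell-1}$ lies in $\M_\ell$ if and only if $\int y^\alpha V\phi\,dy=0$ for all $|\alpha|<\ell$. Furthermore, $\M_1=\ker H$ and $\M\cap L^1\subset\M_2$.

\emph{(ii)} Let $\phi\in\M_\ell$ and $\psi\in\M_{\ell'}$, with $\ell,\ell'\le2$ and $\ell'\ge1$. Then
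\[
Q(\phi,\psi):=-\frac1{8\pi}\big\la V\phi,\;|\cdot|*(V\psi)\big\ra
\]
is well defined, and it equals $\la\phi,\psi\ra$ if $\ell+\ell'\ge2$.
\end{lemma}

\begin{proof}
(i) Lemma \ref{lem:gain} with $v=|\phi|$ gives $\M=\M_0$. Let $\phi\in\M_{\ell-1}$. By \eqref{eq:3G}, $\la y\ra^{\ell-1}V\phi\in L^1$.

Suppose the moments vanish. In the equation for $\phi$ we may subtract from $|x-y|^{-1}$ its Taylor polynomial in $y$ of degree $\ell-1$. The remainder is $O(|y|^\ell|x|^{-\ell}|x-y|^{-1})$, as one checks separately for $|y|\le|x|/2$ and $|y|>|x|/2$. Thus Lemma \ref{lem:gain} applies to $v=|x|^\ell|\phi|$, and $\phi\in\M_\ell$.

Conversely, with a smooth cutoff $\chi$ and $|\alpha|<\ell$,
\[
\Big|\int y^\alpha\chi(y/\rho)V\phi\Big|=\Big|\int\phi\,\Delta\big(y^\alpha\chi(y/\rho)\big)\Big|\les\rho^{\ell-3}\int_{|y|\sim\rho}|\phi| .
\]
This tends to zero if $\phi\in\M_\ell$, if $\phi\in L^1$, or if $\ell=1$ and $\phi\in L^2$.

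Elements of $\M_1$ lie in $H^1$, since $V\phi\in L^1\cap\K$ has finite Coulomb energy. They are therefore in $\ker H$. If $\phi\in\ker H$, then $\phi$ is bounded \cite{Sim}. So $\phi+R_0(0)V\phi$ is a bounded harmonic function in $L^2+C_0$, and it vanishes.

(ii) Let $u=(8\pi)^{-1}|\cdot|*(V\psi)$. Then $-\Delta u=\psi$, and the vanishing moments give $u=O(\la x\ra^{1-\ell'})$. Interior estimates give $\nabla u=O(\la x\ra^{-\ell'})$. Now $Q(\phi,\psi)=\la-\Delta\phi,u\ra$. Integrating by parts with the cutoff $\chi(x/\rho)$ produces an error $O(\rho^{1-\ell-\ell'})$.
\end{proof}

Since $Q$ is the $L^2$ pairing on $\E$, the canonical resonance exists, is unique and is real. We fix a real basis $(\phi_j)$ of $\M$ and give each element a \emph{level} $\ell_j$:
\begin{itemize}
\item level $2$ is an orthonormal basis of $\M_2$;
\item level $1$ is an orthonormal basis of the orthogonal complement of $\M_2$ in $\E$;
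\item level $0$ consists of $\phi_0=\varphi$ if there is a resonance, and is empty otherwise.
\end{itemize}
Put $g_j=-V\phi_j$, so that $\phi_j=G_0*g_j$. Then
\begin{equation}\label{eq:g}
|g_j|\les\la y\ra^{-1-\ell_j}|V|,\qquad \int y^\alpha g_j=0\quad(|\alpha|<\ell_j),
\end{equation}
and $Q_{jk}:=Q(\phi_j,\phi_k)=\delta_{jk}$ whenever $\ell_k\ge1$.

Let $\Phi$ be the column of the $n$ basis functions of levels $0$ and $1$. The vectors $m_j=\int yg_j$ with $\ell_j=1$ are linearly independent, and $\w=-\sum m_j\phi_j$. Hence
\[
B(x,y)=\Phi(x)^T\mathsf B\,\Phi(y),\qquad
\mathsf B=\begin{pmatrix}1&0\\0&(m_j\cdot m_k/12\pi)\end{pmatrix}>0 .
\]
Here and below, blocks belonging to an empty level are omitted.

\subsection{Positive energies}
Fix $\lambda>0$, and write $y=(y_1,y')$ and $r=|y'|$. For a function $F$ of a complex variable $z$, set
\[
\T[F](y)=\frac1\pi\int_{-r}^rF(y_1+is)\,\frac{\cos(\lambda\sqrt{r^2-s^2})}{\sqrt{r^2-s^2}}\,ds .
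\]
The substitution $s=r\cos\theta$ and the formula $\frac1{2\pi}\int_0^{2\pi}e^{i(\alpha\cos\theta+\beta\sin\theta)}d\theta=J_0(\sqrt{\alpha^2+\beta^2})$ give
\begin{equation}\label{eq:plane}
\T[e^{i\sigma z}](y)=e^{i\sigma y_1}J_0\big(r\sqrt{\lambda^2-\sigma^2}\big),\qquad\sigma\in\C .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $x=(1,0,0)$. There is an absolute constant $C$ such that, for all $\lambda>0$, all integers $N\ge1$ and all $y$ with $y_1\ne1$ and $r>0$,
\[
\Big|\T\Big[\frac{z^N}{1-z}\Big](y)\Big|\le C\frac{|y|^N}{|x-y|}.
\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Let $a=1-y_1$, so that $1-z=a-is$ and $|z|\le|y|$. If $|a|\ge r$, taking absolute values proves the claim.

Assume $|a|<r$, so that $|x-y|\sim r$. The range $|s|\ge r/2$ contributes $O(|y|^N/r)$. On $|s|<r/2$ write $(a-is)^{-1}=(a+is)/(a^2+s^2)$. The term with numerator $a$ also contributes $O(|y|^N/r)$. By parity, it remains to estimate
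\[
\int_0^{r/2}\frac{s\,\Imag(y_1+is)^N}{a^2+s^2}\,\frac{\cos q(s)}{\sqrt{r^2-s^2}}\,ds,\qquad q(s)=\lambda\sqrt{r^2-s^2}.
\]
Where $s\ge|y_1|$ we have $|y_1+is|^N\le\sqrt2\,s|y|^{N-1}$. That range contributes $O(|y|^{N-1})$, which is $O(|y|^N/r)$.

On $0<s<s_*:=\min(r/2,|y_1|)$ we have $\Imag(y_1+is)^N=\pm(y_1^2+s^2)^{N/2}\sin p(s)$, where $p(s)=N\arctan(s/|y_1|)$. The function
\[
\frac{s^2}{a^2+s^2}\,\frac{(y_1^2+s^2)^{N/2}}{\sqrt{r^2-s^2}}
\]
is increasing and $O(|y|^N/r)$. By the second mean value theorem, it suffices to prove
\begin{equation}\label{eq:osc}
\Big|\int_{s_0}^{s_*}\sin p(s)\cos q(s)\,\frac{ds}s\Big|\les1,\qquad0\le s_0\le s_* .
\end{equation}

Let $\tau=N/|y_1|$. On $(0,s_*)$,
\[
\frac\tau2\le p'\le\tau,\qquad\frac{\lambda s}r\le|q'|\le\frac{2\lambda s}r,\qquad|p''|\le\frac{2p'}s,\qquad|q''|\le\frac{2|q'|}s .
\]
The range $s\le1/\tau$ contributes at most $1$, since $|\sin p|\le\tau s$. The range $\tau/8\le\lambda s/r\le2\tau$ contributes at most $\log16$.

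What is left consists of at most two intervals in $[1/\tau,\infty)$. On each of them, one of $p'$ and $|q'|$ is at least twice the other. The phases $\Psi=p\pm q$ therefore satisfy $|\Psi'|\ge(p'+|q'|)/3\ge\tau/6$ and $|\Psi''|\le6|\Psi'|/s$. One integration by parts bounds $\int e^{i\Psi}ds/s$ by a constant times $1+\int_{1/\tau}^\infty\tau^{-1}s^{-2}ds=2$. This proves \eqref{eq:osc}.
\end{proof}

\begin{proposition}\label{prop:carleman}
There is an absolute constant $C_0$ with the following property. Let $\lambda>0$ and $N\ge1$. Suppose that $f\in\K$, that $\la y\ra^{N-1}f\in L^1$, and that $\widehat f=0$ on the sphere $|\xi|=\lambda$. Then
\[
|x|^N|R_0(\lambda)f(x)|\le C_0\int\frac{|y|^N|f(y)|}{|x-y|}\,dy .
\]
\end{proposition}

\begin{proof}
By rotation and scaling, take $x=(1,0,0)$. For $|\sigma|<\lambda$, the function \eqref{eq:plane} is the average of $e^{i\xi y}$ over the circle $\{|\xi|=\lambda,\ \xi_1=\sigma\}$. Its integral against $f$ therefore vanishes. Its $j$th derivative in $\sigma$ is $O(\la y\ra^j)$ near $\sigma=0$, so we may differentiate $N-1$ times. This gives
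\begin{equation}\label{eq:moments}
\int\T[z^j]\,f\,dy=0,\qquad0\le j<N .
\end{equation}

Let $a=1-y_1\ne0$. Sommerfeld's identity, which is the Fourier representation of $G_\lambda$ in the variable $y'$, reads
\[
\frac{e^{i\lambda|x-y|}}{|x-y|}=E+i\int_0^\lambda e^{i\sigma|a|}J_0\big(r\sqrt{\lambda^2-\sigma^2}\big)\,d\sigma ,
\]
where
\[
E=\int_0^\infty e^{-\kappa|a|}J_0\big(r\sqrt{\lambda^2+\kappa^2}\big)\,d\kappa\in\R .
\]
Write $(1-z)^{-1}=\pm\int_0^\infty e^{\mp\kappa(1-z)}d\kappa$ for $\pm a>0$. Then \eqref{eq:plane} gives $\T[(1-z)^{-1}]=E\operatorname{sgn}a$. Use Sommerfeld's identity if $a>0$, and its complex conjugate if $a<0$. We obtain
\[
\frac{e^{i\lambda|x-y|}}{|x-y|}-i\int_0^\lambda e^{i\sigma a}J_0\big(r\sqrt{\lambda^2-\sigma^2}\big)\,d\sigma
=\T\Big[\frac1{1-z}\Big]+\chi_{\{y_1>1\}}\frac{2\cos\lambda|x-y|}{|x-y|}.
\]
The $\sigma$-integral is annihilated by $f$. By \eqref{eq:moments}, we may also replace $1/(1-z)$ by $z^N/(1-z)$. Thus
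\[
4\pi R_0(\lambda)f(x)=\int\Big(\T\Big[\frac{z^N}{1-z}\Big]+\chi_{\{y_1>1\}}\frac{2\cos\lambda|x-y|}{|x-y|}\Big)f(y)\,dy .
\]
Now apply Lemma \ref{lem:kernel}, noting that $|y|\ge1$ when $y_1>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
By conjugation, assume $\lambda>0$. By the Fredholm alternative, we must show that a bounded solution of $u=-R_0(\lambda)Vu$ vanishes.

Lemma \ref{lem:gain} gives $u=O(\la x\ra^{-1})$, so $f=-Vu\in L^1\cap\K$. Since $V$ is real,
\[
0=\Imag\la\bar f,u\ra=\Imag\la\bar f,R_0(\lambda)f\ra=\frac\lambda{16\pi^2}\int_{S^2}|\widehat f(\lambda\omega)|^2\,d\omega .
\]
Suppose $u=O(\la x\ra^{-N})$. Then $\la y\ra^{N-1}f\in L^1$, and Proposition \ref{prop:carleman} shows that $v=|x|^N|u|$ satisfies
\begin{equation}\label{eq:v}
v(x)\le C_0\int\frac{|V(y)|v(y)}{|x-y|}\,dy .
\end{equation}
Lemma \ref{lem:gain} gives $u=O(\la x\ra^{-N-1})$. By induction, $v$ is bounded and satisfies \eqref{eq:v} for every $N$.

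Assume $u\ne0$, and let $\rho_*\in(0,\infty]$ be the supremum of $|x|$ on its support. By \eqref{eq:shell}, choose $\rho\in(0,\rho_*)$ with $C_0\|\chi_{\{\rho<|y|<\rho_*\}}V\|_\K\le1/2$. Then \eqref{eq:v} gives
\[
\||x|^Nu\|_\infty\le2C_0\rho^N\|V\|_\K\|u\|_\infty .
\]
Letting $N\to\infty$, we find that $u=0$ for $|x|>\rho$, a contradiction.

It follows that $R(\lambda):=(I+R_0(\lambda)V)^{-1}R_0(\lambda)$ is defined in a neighborhood of $\R\setminus\{0\}$ in the closed upper half-plane. For $f\in C_c^\infty$, the function $u=R(\lambda)f\in L^\infty$ depends continuously on $\lambda$, and it is $O(\la x\ra^{-1})$ by Lemma \ref{lem:gain}. Hence $Vu\in L^1\cap\K\subset H^{-1}$. If $\Imag\lambda>0$, then $u=R_0(\lambda)(f-Vu)\in H^1$, so $u=(H-\lambda^2)^{-1}f$. The resolvent thus has continuous boundary values on $(0,\infty)$, which proves absolute continuity.
\end{proof}

Stone's formula now takes the form
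\begin{equation}\label{eq:stone}
\la f_1,\theta(H)P_cf_2\ra=\lim_{\delta\downarrow0}\frac1{\pi i}\int_{\delta<|\lambda|<1/\delta}\theta(\lambda^2)\,\la f_1,R(\lambda)f_2\ra\,\lambda\,d\lambda ,
\end{equation}
for bounded Borel functions $\theta$ and $f_1,f_2\in C_c^\infty$.

\subsection{Wiener spaces}
Let $\Omega$ be a compact interval, the line, or a set $\{|\lambda|\ge L\}$. Denote by $\W(\Omega)$ the Banach algebra of restrictions to $\Omega$ of functions $a(\lambda)=\int e^{i\lambda s}d\mu(s)$. The norm is the infimum of the total variation of $\mu$.

For continuous $a$, the Hahn--Banach theorem identifies this norm with the supremum of $|\int a\theta|$ over test functions $\theta$ supported in the interior of $\Omega$ with $\|\widehat\theta\|_\infty\le1$. The norms below are therefore measurable in the space variables, and Minkowski's inequality applies.

Let $\V(\Omega)$ be the Banach algebra obtained by adjoining the identity to the kernels with
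\[
\|T\|_\V=\sup_x\int\|T(\cdot,x,y)\|_{\W(\Omega)}\,dy<\infty .
\]
It acts on $L^\infty_x\W$, and $\|R_0V\|_\V\le\|V\|_\K/4\pi$. For a kernel independent of $\lambda$, the $\V$ norm is the operator norm on $L^\infty$. We call a kernel $K$ \emph{regular} on $\Omega$ if $\partial_\lambda K\in L^\infty_{x,y}\W(\Omega)$.

For $\Omega=[-\epsilon,\epsilon]$ we also use the spaces
\[
\W^1=\{a:a,a'\in\W\},\qquad\Sy=\{a\in\W:\lambda a\in\W^1\},
\]
\[
\Y=\big\{F(\lambda,x):\|F(\cdot,x)\|_\W\les\la x\ra^{-1},\ \|\partial_\lambda F(\cdot,x)\|_\W\les1\big\},
\]
and $\Y_0=\{F\in\Y:F(0,\cdot)=0\}$. Both $\W^1$ and $\Sy$ are algebras. By Wiener's lemma, their nowhere vanishing elements are invertible. The formula
\[
a(\lambda)-a(0)=\lambda\int_0^1a'(\theta\lambda)\,d\theta
\]
shows that $\W^1=\C+\lambda\Sy$, and that $F/\lambda\in L^\infty_x\W$ for $F\in\Y_0$. The product rule then gives the following.
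\begin{enumerate}
\item[(W1)] $\W^1\Y\subset\Y$, \ $\Sy\Y_0\subset\Y_0$, \ and $\lambda\Sy\Y\subset\Y_0$.
\item[(W2)] If $F_1,F_2\in\Y$, then $F_1\otimes F_2$ is regular. If $F_1,F_2\in\Y_0$, then so is $\lambda^{-1}F_1\otimes F_2$.
\end{enumerate}

\subsection{Regular points and regular Hamiltonians}
Let $U=V+\Pi$, where $\Pi$ is a symmetric finite linear combination of operators $g_j\otimes g_k$, possibly zero. Put
\[
A(\lambda)=(I+R_0(\lambda)U)^{-1},\qquad R_U=AR_0=R_0A^T .
\]

\begin{lemma}\label{lem:inverse}
\emph{(i)} If $I+R_0(\lambda_0)U$ is invertible on $L^\infty$, with $\lambda_0\in\R$, then $A\in\V(\Omega)$ for some interval $\Omega$ centered at $\lambda_0$.

\emph{(ii)} If $\Pi=0$, then $A\in\V(\Omega)$ for $\Omega=\{|\lambda|\ge L\}$ and $L$ large.

In both cases $R_U$ is regular on $\Omega$.
\end{lemma}

\begin{proof}
Write $T=R_0U$.

(i) The operator $A(\lambda_0)-I=-A(\lambda_0)T(\lambda_0)$ is a norm limit of finite-rank integral operators, so $A(\lambda_0)\in\V$. On $\Omega=[\lambda_0-\epsilon,\lambda_0+\epsilon]$ we have $\|\lambda-\lambda_0\|_\W\les\epsilon$ by scaling. Hence $\|e^{i\lambda s}-e^{i\lambda_0s}\|_\W\les\epsilon|s|$. The parts of $T-T(\lambda_0)$ that come from $\Pi$, or from a potential in $C_c^\infty$, thus have $\V$ norm $O(\epsilon)$. By density, $\|T-T(\lambda_0)\|_\V\to0$ as $\epsilon\to0$. A Neumann series gives the claim.

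(ii) Since $A=(I-T)(I-T^2)^{-1}$, it suffices to show that $\|T^2\|_\V\to0$ as $L\to\infty$. By density we may assume $V\in C_c^\infty$. Put $d=|x-y|$ and $e=(x-y)/d$, and use the spheroidal coordinates
\[
z(s,\omega)=\frac{x+y}2+\frac12\big(s\,\omega_1e+\sqrt{s^2-d^2}\,\omega'\big),\qquad s>d,\quad\omega=\omega_1e+\omega'\in S^2,\quad\omega'\perp e .
\]
They satisfy $|x-z|+|z-y|=s$ and $dz=\frac12|x-z||z-y|\,ds\,d\omega$. Therefore
\[
(R_0VR_0)(\lambda,x,y)=\frac1{32\pi^2}\int_{S^2}\int_d^\infty e^{i\lambda s}V(z(s,\omega))\,ds\,d\omega .
\]
Each curve $s\mapsto z(s,\omega)$ is planar, with two monotone coordinates. Its length inside the support of $V$ is thus bounded uniformly. So $\chi_{\{s>d\}}V(z(s,\omega))$ has uniformly bounded variation in $s$, and $\lambda R_0VR_0\in L^\infty_{x,y}\W(\R)$. Since $\|\lambda^{-1}\|_{\W(\Omega)}\les1/L$, we get $\|T^2\|_\V\les1/L$.

Finally, the identity $R_U(\lambda)-R_U(\mu)=A(\lambda)(R_0(\lambda)-R_0(\mu))A(\mu)^T$ gives $\partial_\lambda R_U=A(\partial_\lambda R_0)A^T$. The middle factor has the kernel $\frac i{4\pi}e^{i\lambda|x-y|}\in L^\infty_{x,y}\W$, so $R_U$ is regular.
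\end{proof}

By Theorem \ref{thm:positive}, $R(\lambda)$ is regular near infinity and near every real $\lambda_0\ne0$.

\subsection{Exceptional Hamiltonians}
We treat all three kinds together. The Gram matrix $\Gamma_{jk}=\la g_j,\phi_k\ra=\la g_j,R_0(0)g_k\ra$ is positive definite. From now on we take
\[
\Pi=\sum_{j,k}(\Gamma^{-1})_{jk}\,g_j\otimes g_k,\qquad U=V+\Pi .
\]
Then $\Pi\phi_j=g_j$, so $U\phi_j=0$.

The operator $I+R_0(0)U$ is invertible. Indeed, if $u+R_0(0)Uu=0$, then $\la g_j,u\ra=-\la\phi_j,Uu\ra=0$ for all $j$. Hence $\Pi u=0$ and $u\in\M$, and so $u=0$ because $\Gamma$ is invertible.

Lemma \ref{lem:inverse} therefore applies on $\Omega=[-\epsilon,\epsilon]$. We shall decrease $\epsilon$ finitely many times. Two further properties are needed.
\begin{enumerate}
\item[(W3)] If $F_1,F_2\in\Y$, then $\la F_1,UF_2\ra\in\W^1$. This function vanishes at $0$ if one factor is in $\Y_0$. Its derivative also vanishes at $0$ if both factors are.
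\item[(W4)] $A$ preserves $\Y$ and $\Y_0$.
\end{enumerate}
The first follows from \eqref{eq:3G}. For the second, let $u=AF\in L^\infty_x\W$. Apply Lemma \ref{lem:gain} to $v(x)=\|u(\cdot,x)\|_\W$, using $u=F-R_0\Pi u-R_0Vu$. This gives $v\les\la x\ra^{-1}$, hence $Uu\in L^1_x\W$. Then $\partial_\lambda u=A\big(\partial_\lambda F-(\partial_\lambda R_0)Uu\big)\in L^\infty_x\W$.

Put $h_0=G_\lambda-G_0$. For $m\ge1$, let
\[
h_m(\lambda,x)=\lambda^{-m}\Big(G_\lambda(x)-\sum_{k<m}\frac{(i\lambda)^k|x|^{k-1}}{4\pi\,k!}\Big)
=\frac{i^m}{4\pi(m-1)!\,|x|}\int_0^{|x|}(|x|-s)^{m-1}e^{i\lambda s}\,ds .
\]
For $|\alpha|\le m$, the function $\partial_x^\alpha h_m$ is the Fourier transform of a measure on $[0,|x|]$ of mass $O(|x|^{m-1-|\alpha|})$. Hence
\begin{equation}\label{eq:h}
\|\partial_\lambda^k\partial_x^\alpha h_m(\cdot,x)\|_{\W(\R)}\les|x|^{m-1-|\alpha|+k},\qquad|\alpha|\le m,\quad k\ge0 .
\end{equation}
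At $\lambda=0$,
\[
h_0=0,\qquad h_1=\frac i{4\pi},\qquad h_2=-\frac{|x|}{8\pi},\qquad h_3=-\frac{i|x|^2}{24\pi},\qquad\partial_\lambda h_m=h_{m+1}.
\]

\begin{lemma}\label{lem:moments}
Let $d_j=(R_0(\lambda)-R_0(0))g_j$.

\emph{(i)} We have $d_j=\lambda^{\ell_j}e_j$, where $e_j=h_{\ell_j}*g_j\in\Y$. If $\ell_j\le1$, then $e_j\in\Y_0$.

\emph{(ii)} Let $\ell_j\le\ell_k$ and $\nu=\ell_j+\ell_k$. Then
\[
\la g_j,d_k\ra=\chi_{\{\nu\ge3\}}\lambda^2Q_{jk}+\lambda^\nu q_{jk}(\lambda),\qquad q_{jk}\in\W^1 .
\]
Here $q_{jk}(0)=0$ if $\nu\in\{0,1,3\}$, and $q_{jk}(0)=Q_{jk}$ if $\nu=2$. For $(\ell_j,\ell_k)=(0,0)$, $(0,1)$ and $(1,1)$, the derivative $q_{jk}'(0)$ equals $i$, $0$ and $i\,m_j\cdot m_k/12\pi$, respectively.
\end{lemma}

\begin{proof}
Let $d\omega_\ell=(1-\theta)^{\ell-1}d\theta/(\ell-1)!$ on $[0,1]$ for $\ell\ge1$, and let $\omega_0=\delta_1$. By \eqref{eq:3G} and \eqref{eq:g}, $\la y\ra^{\ell_j}g_j\in L^1$ and
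\begin{equation}\label{eq:theta}
\int\frac{|y|^{\ell_j}|g_j(y)|}{|z-\theta y|}\,dy\les\frac1{\theta\la z/\theta\ra}\le\frac1{\max(\theta,|z|)} .
\end{equation}

(i) The identity $d_j=\lambda^{\ell_j}e_j$ uses only that $\int g_j=0$ when $\ell_j=2$. By Taylor's formula and the vanishing moments,
\begin{equation}\label{eq:e}
e_j(\lambda,x)=\iint g_j(y)\,\big[(-y\cdot\nabla)^{\ell_j}h_{\ell_j}\big](\lambda,x-\theta y)\,d\omega_{\ell_j}(\theta)\,dy .
\end{equation}
Now \eqref{eq:h} and \eqref{eq:theta} give $\|e_j\|_\W\les|x|^{-1}$ and $\|\partial_\lambda e_j\|_\W\les1$. For $|x|\le1$, the bound $\|e_j\|_\W\les1$ follows directly from \eqref{eq:h}. If $\ell_j\le1$, then $e_j(0,\cdot)=0$.

(ii) For $\lambda\ne0$ the stated identity holds with $q_{jk}=\la g_j,h_\nu*g_k\ra$. When $\nu=4$ we use here that $|\cdot|^2*g_k$ is constant and $\int g_j=0$. Taylor's formula in both variables gives
\begin{equation}\label{eq:q}
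q_{jk}=\int g_j(x)g_k(y)\,\big[(x\cdot\nabla)^{\ell_j}(-y\cdot\nabla)^{\ell_k}h_\nu\big](\lambda,\theta x-\theta'y)\,d\omega_{\ell_j}(\theta)\,d\omega_{\ell_k}(\theta')\,dx\,dy .
\end{equation}

To justify this, note that for almost every $(x,y)$ the argument $\theta x-\theta'y$ vanishes only at $\theta=\theta'=0$. Near that point the derivatives of $h_\nu$ of order less than $\nu$ are bounded, and those of order $\nu$ are integrable in $(\theta,\theta')$. For fixed $\lambda\ne0$, the derivatives of order less than $\nu$ grow at most like $|x|^{\max(\nu-2,0)}$, and $\nu-2\le\min(\ell_j,\ell_k)$. All the subtracted Taylor terms are therefore integrable against $g_j(x)g_k(y)$, and they integrate to zero by \eqref{eq:g}.

Apply \eqref{eq:h} in \eqref{eq:q}, and then \eqref{eq:theta} in whichever variable has the larger parameter. This gives
\[
\|q_{jk}\|_\W\les\iint\frac{d\omega_{\ell_j}(\theta)\,d\omega_{\ell_k}(\theta')}{\max(\theta,\theta')}<\infty,\qquad
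\|q_{jk}'\|_\W\les\big\||x|^{\ell_j}g_j\big\|_1\big\||y|^{\ell_k}g_k\big\|_1<\infty .
\]

The values at $0$ are obtained by inserting $h_\nu(0,\cdot)$ or $h_{\nu+1}(0,\cdot)$ in \eqref{eq:q}. For $\nu=1,3$, the function $h_\nu(0,\cdot)$ is a polynomial of degree $\nu-1$ and contributes nothing. The function $h_2(0,\cdot)$ gives $Q_{jk}$, which vanishes for levels $(0,1)$. Finally, $(\int g_0)^2=4\pi$ and $(x\cdot\nabla)(-y\cdot\nabla)h_3(0,\cdot)=i\,x\cdot y/12\pi$.
\end{proof}

Let $P_0=\sum_{\ell_j\ge1}\phi_j\otimes\phi_j$ be the orthogonal projection onto $\E$.

\begin{proposition}\label{prop:resolvent}
For small $\epsilon$, there are a symmetric $n\times n$ matrix $b$ with entries in $\Sy$ and $b(0)=i\mathsf B$, and a column $\sigma$ with entries in $\Y_0$, such that $R-\Sigma$ is regular on $[-\epsilon,\epsilon]$. Here
\[
\Sigma(\lambda)=-\frac{P_0}{\lambda^2}+\frac1\lambda\Big(\Phi(x)^Tb(\lambda)\Phi(y)+\Phi(x)^T\sigma(\lambda,y)+\sigma(\lambda,x)^T\Phi(y)\Big).
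\]
\end{proposition}

\begin{proof}
\emph{Reduction to a matrix.} Since $U\phi_j=0$, we have $A\phi_j=\phi_j$. Hence
\[
\psi_j:=R_Ug_j=\phi_j+Ad_j=\phi_j+\lambda^{\ell_j}\eta_j,\qquad\eta_j:=Ae_j .
\]
By (W4), $\eta_j\in\Y$, and $\eta_j\in\Y_0$ if $\ell_j\le1$. Define the symmetric matrix $D_{jk}=\Gamma_{jk}-\la g_j,\psi_k\ra$. Whenever $\lambda\ne0$ and $D$ is invertible,
\begin{equation}\label{eq:krein}
R=R_U+\psi(x)^TD^{-1}\psi(y).
\end{equation}
Indeed, let $c=D^{-1}\la\psi,f\ra$ and $u=R_Uf+\psi^Tc$. Then $\la g,u\ra=\Gamma c$, so $\Pi u=g^Tc$ and $(I+R_0V)u=R_0f$.

Using $A=I-R_0UA$, $R_0g_j=\phi_j+d_j$ and $U\phi_j=0$, we find
\[
-D_{jk}=\la g_j,Ad_k\ra=\la g_j,d_k\ra-\la d_j,UAd_k\ra=\chi_{\{\nu\ge3\}}\lambda^2Q_{jk}+\lambda^\nu p_{jk},
\]
where $p_{jk}=q_{jk}-\la e_j,U\eta_k\ra\in\W^1$. Put $s_{jk}=(p_{jk}-p_{jk}(0))/\lambda\in\Sy$. Group the entries into blocks by level, indicated by superscripts. Lemma \ref{lem:moments} and (W3) give
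\begin{equation}\label{eq:D}
-D=\begin{pmatrix}
\lambda s^{00}&\lambda^2s^{01}&\lambda^3s^{02}\\
\lambda^2s^{10}&\lambda^2(I+\lambda s^{11})&\lambda^4s^{12}\\
\lambda^3s^{20}&\lambda^4s^{21}&\lambda^2(I+\lambda^2p^{22})
\end{pmatrix},
\end{equation}
with $s^{00}(0)=i$, $s^{01}(0)=0$ and $s^{11}(0)=(i\,m_j\cdot m_k/12\pi)$.

\emph{Elimination of level $2$.} For small $\epsilon$, the matrix $(D^{22})^{-1}+\lambda^{-2}I$ has entries in $\W^1$. Taking the Schur complement,
\[
\psi^TD^{-1}\psi=(\psi^{(2)})^T(D^{22})^{-1}\psi^{(2)}+\widetilde\psi^{\,T}\widetilde D^{-1}\widetilde\psi .
\]
Since $\psi^{(2)}=\phi^{(2)}+\lambda^2\eta^{(2)}$, the first term equals $-\lambda^{-2}\sum_{\ell_j=2}\phi_j\otimes\phi_j$ plus a regular kernel, by (W2).

The matrix $-\widetilde D$ has the form of the upper left $2\times2$ part of \eqref{eq:D}, with $s$ replaced by $\tilde s\in s+\lambda^3\Sy$. For $\ell_j\le1$ we have $\widetilde\psi_j=\phi_j+\lambda^{\ell_j}\tilde\eta_j$, where
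\begin{equation}\label{eq:eta}
\tilde\eta_j=\eta_j-\lambda\big(s^{\ell_j2}(I+\lambda^2p^{22})^{-1}\psi^{(2)}\big)_j .
\end{equation}
By (W1), $\tilde\eta_j\in\Y_0$.

\emph{Levels $0$ and $1$.} For small $\epsilon$, the functions
\[
X=(I+\lambda\tilde s^{11})^{-1},\qquad\gamma=(\tilde s^{00}-\lambda\tilde s^{01}X\tilde s^{10})^{-1}
\]
exist and have entries in $\Sy$. Let $J$ be the coordinate projection onto level $1$. Block inversion gives $\widetilde D^{-1}=-\lambda^{-2}J+\lambda^{-1}b$, with
\begin{equation}\label{eq:b}
b=\begin{pmatrix}-\gamma&\gamma\tilde s^{01}X\\X\tilde s^{10}\gamma&\tilde s^{11}X-X\tilde s^{10}\gamma\tilde s^{01}X\end{pmatrix}.
\end{equation}
Thus $D$ is invertible for $0<|\lambda|\le\epsilon$, and $b(0)=i\mathsf B$.

Write $\widetilde\psi=\Phi+\xi$, where $\xi_j=\lambda^{\ell_j}\tilde\eta_j\in\Y_0$, and put $\sigma=b\xi-J\tilde\eta$. By (W1), $\sigma$ has entries in $\Y_0$. Since $J\xi=\lambda J\tilde\eta$,
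\[
\widetilde\psi^{\,T}\widetilde D^{-1}\widetilde\psi=-\frac{\Phi^TJ\Phi}{\lambda^2}+\frac{\Phi^Tb\Phi+\Phi^T\sigma+\sigma^T\Phi}\lambda+\frac{\xi^Tb\xi}\lambda-\tilde\eta^TJ\tilde\eta .
\]
In each product the left factor is evaluated at $x$ and the right factor at $y$. The last two terms are regular by (W1) and (W2), and $R_U$ is regular by Lemma \ref{lem:inverse}. The claim follows from \eqref{eq:krein}.
\end{proof}

\subsection{Decay estimates}
For $a(\lambda)=\int e^{i\lambda s}d\mu(s)\in\W(\R)$, define
\begin{equation}\label{eq:J}
\J_ta:=\lim_{\delta\downarrow0}\frac1{\pi i}\int e^{-(it+\delta)\lambda^2}a(\lambda)\,d\lambda=-ic_t\int e^{is^2/4t}\,d\mu(s).
\end{equation}
Thus $|\J_ta|\les t^{-1/2}\|a\|_\W$, and $\J_ta=-ic_t(a(0)+o(1))$ as $t\to\infty$. If $a(0)=0$, the inequality $|e^{is^2/4t}-1|\les|s|t^{-1/2}$ gives
\begin{equation}\label{eq:J1}
|\J_ta|\les t^{-1}\|a'\|_\W .
\end{equation}
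For any $a$ with $a'\in\W(\R)$, integration by parts in the defining limit gives
\begin{equation}\label{eq:J2}
|\J_t(\lambda a)|\les t^{-3/2}\|a'\|_\W .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\chi\in C_c^\infty(-\epsilon,\epsilon)$ be even and equal to $1$ near $0$. The kernel $R-\chi\Sigma$ is regular near $0$ by Proposition \ref{prop:resolvent}. It is regular near every other point and near infinity by Lemma \ref{lem:inverse} and Theorem \ref{thm:positive}. A partition of unity applied to its derivative shows that it is regular on $\R$.

In \eqref{eq:stone} take $\theta(E)=e^{-(it+\delta')E}$ for $E>0$, and let $\delta'\downarrow0$. By \eqref{eq:J2}, $R-\chi\Sigma$ contributes a kernel of size $O(t^{-3/2})$. The term $\lambda^{-1}\chi P_0$ is odd and contributes nothing. So $K_t=e^{-itH}P_c$ satisfies, uniformly in $x$ and $y$,
\begin{equation}\label{eq:three}
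K_t(x,y)=\Phi(x)^T\beta(t)\Phi(y)+\Phi(x)^Ta(t,y)+a(t,x)^T\Phi(y)+O(t^{-3/2}).
\end{equation}
Here $\beta=\J_t(\chi b)$ and $a=\J_t(\chi\sigma)$. By \eqref{eq:J} and \eqref{eq:J1},
\begin{equation}\label{eq:beta}
|\beta(t)|\les t^{-1/2},\qquad\frac{\beta(t)}{c_t}\to\mathsf B,\qquad|a(t,x)|\les\min\big(t^{-1/2}\la x\ra^{-1},\,t^{-1}\big).
\end{equation}

(a) Estimate \eqref{eq:pointwise} follows from \eqref{eq:three} and \eqref{eq:beta}. Let $|f_k|\le\chi_{E_k}$ for $k=1,2$, and put $\mu=|E_1||E_2|$. By \eqref{eq:pointwise} and $L^2$ boundedness,
\[
|\la f_1,K_tf_2\ra|\les\min\big(t^{-3/2}\mu+t^{-1/2}\mu^{2/3},\ \mu^{1/2}\big)\les t^{-1/2}\mu^{2/3}.
\]
For the last step, use the first bound if $\mu\le t^3$ and the second otherwise. This is the $L^{3/2,1}\to L^{3,\infty}$ estimate. Real interpolation with the $L^2$ bound \cite{BeLo} gives free decay for $3/2<p\le2$.

(b) For $t\ge t_0$ with $t_0$ large, let $M(t)$ be the principal square root of $\beta(t)/c_t$. It is symmetric and converges to $\mathsf B^{1/2}$. Define the column
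\[
\zeta(t,x)=M(t)\Phi(x)+c_t^{-1}M(t)^{-1}a(t,x).
\]
By \eqref{eq:beta}, $|\zeta|\les\la x\ra^{-1}$ and $\zeta(t)\to\mathsf B^{1/2}\Phi$ uniformly. The kernel $c_t\,\zeta(t,x)^T\zeta(t,y)$ equals the first three terms of \eqref{eq:three} plus
\[
c_t^{-1}a(t,x)^TM^{-2}a(t,y)=O(t^{1/2}t^{-2})=O(t^{-3/2}).
\]
For $t<t_0$ take $\zeta=\mathsf B^{1/2}\Phi$, and note that $t^{-1/2}\les t^{-3/2}$ there.

Thus $\|Z(t)\|_{L^1\to L^\infty}\les t^{-3/2}$ for all $t>0$. By (a) and $\la x\ra^{-1}\in L^{3,\infty}$, we also have $\|Z(t)\|_{L^{3/2,1}\to L^{3,\infty}}\les t^{-1/2}$. Real interpolation gives free decay for $1\le p<3/2$.

We have shown that $c_t^{-1}K_t\to B$ in the $L^1\to L^\infty$ norm. The operators of rank less than $n$ form a closed set that does not contain $B$. This proves that the rank is optimal.

(c) If $n=0$, interpolate between the $L^1\to L^\infty$ and $L^2$ bounds.

Let $n\ge1$, and fix a real $f\in C_c^\infty$ with $\la f,Bf\ra>0$. Then $|\la f,K_tf\ra|\gtrsim t^{-1/2}$ for large $t$. For $p<3/2$ the matching upper bound follows from (b), because $\la x\ra^{-1}\in L^{p'}$. For these $p$, free decay is faster than $t^{-1/2}$, so it fails.

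It remains to consider $p=3/2$. The operator $R(\lambda)|V|$ is bounded on $L^\infty$, locally uniformly near $\R\setminus\{0\}$ in the closed upper half-plane. It is symmetric for the bilinear pairing defined by $|V|dx$. By duality and interpolation, $|V|^{1/2}R(\lambda)|V|^{1/2}$ is locally uniformly bounded on $L^2$. The same holds for $R_0$.

These bounds mean that $|V|^{1/2}$ is smooth in Kato's sense, relative to both $H$ and $-\Delta$, on compact subsets of $(0,\infty)$. Hence the wave operators exist and are complete \cite[Theorems XIII.30 and XIII.31]{ReSi}. So $K_tf-e^{it\Delta}f_+\to0$ in $L^2$, where $f_+$ has the same spectral measure for $-\Delta$ as $P_cf$ has for $H$. By \eqref{eq:stone} and Proposition \ref{prop:resolvent}, as $\rho\to0$,
\[
(2\pi)^{-3}\int_{|\xi|<\rho}|\widehat f_+|^2\,d\xi=\frac{2\rho}\pi\la f,Bf\ra+o(\rho).
\]
If $\widehat f_+$ were in $L^3$, H\"older's inequality would make the left side $o(\rho)$. Therefore $\widehat f_+\notin L^3$.

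By the asymptotics of the free evolution, $t^{3/2}|K_tf(2t\xi)|$ converges in $L^2_\xi$ to a positive multiple of $|\widehat f_+|$. Its $L^3_\xi$ norm is a constant multiple of $t^{1/2}\|K_tf\|_3$. Fatou's lemma along subsequences gives $t^{1/2}\|K_tf\|_3\to\infty$.
\end{proof}

\subsection{The explicit expansion}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
The extra hypothesis gives $\la y\ra V\in L^1\cap\K$ and $\la y\ra^{\ell_j+2}g_j\in L^1\cap\K$. We use it to identify $\beta$ and $a$ in \eqref{eq:three} up to $O(t^{-3/2})$.

\emph{Improved regularity.} By \eqref{eq:h} and \eqref{eq:q}, each $q_{jk}$ now has three derivatives in $\W$. For $\ell_j\le1$ put $v_j=e_j/\lambda$. Formula \eqref{eq:e} gives $\|\partial_\lambda^2e_j\|_\W\les\la x\ra$, so
\[
\|v_j(\cdot,x)\|_\W\les1,\qquad\|\partial_\lambda v_j(\cdot,x)\|_\W\les\la x\ra .
\]
It follows that $R_0Uv_j\in\Y$. It also follows that $\la v_j,Uv_k\ra$ and $\la v_j,UF\ra$ lie in $\W^1$, for $\ell_k\le1$ and $F\in\Y$. Hence
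\[
\eta_j=e_j-\lambda AR_0Uv_j\in e_j+\lambda\Y .
\]
Consequently $\la e_j,U\eta_k\ra$ belongs to $\lambda^2\W^1$ if $\ell_k\le1$, and to $\lambda\W^1$ if $\ell_k=2$.

Therefore $s^{00}$, $s^{01}$ and $s^{11}$ have entries in $\C+\lambda\W^1$, while $s^{02}$ and $s^{12}$ have entries in $\W^1$. The space $\C+\lambda\W^1$ is an algebra in which nowhere vanishing elements are invertible. So \eqref{eq:b} and \eqref{eq:eta} give $b\in i\mathsf B+\lambda\W^1$ and $\tilde\eta_j\in e_j+\lambda\Y$. From $\sigma=b\xi-J\tilde\eta$ we conclude that
\[
\sigma_0\in ie_0+\lambda\Y,\qquad\sigma_j\in-e_j+\lambda\Y\quad(\ell_j=1).
\]

\emph{The time integrals.} By \eqref{eq:J2}, the remainders in $\lambda\W^1$ and $\lambda\Y$ contribute $O(t^{-3/2})$. The cutoff $\chi$ can be removed from the main terms with the same error, since $(1-\chi)/\lambda$, $e_j$ and their $\lambda$-derivatives lie in $\W(\R)$, uniformly in $x$. Thus, up to $O(t^{-3/2})$, we have $\beta=c_t\mathsf B$ and
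\[
a_0=c_t\int\frac{e^{i|x-y|^2/4t}-1}{4\pi|x-y|}\,g_0(y)\,dy,\qquad a_j=-\frac{c_t}{4\pi}\,\kappa_t*g_j\quad(\ell_j=1).
\]
Since $\big||x-y|^2-|x|^2\big|\le2|y||x-y|+|y|^2$,
\[
a_0=c_t(e^{i|x|^2/4t}-1)\varphi(x)+O(t^{-3/2}).
\]
Next, $\kappa_t(x)=\kappa(|x|/\sqrt t)$, where $\kappa(r)=r^{-1}\int_0^re^{is^2/4}ds$. Differentiating gives $|\nabla\kappa_t|\le2/|x|$ and $|\nabla^2\kappa_t|\les1/t$. Hence
\[
a_j=\frac{c_t}{4\pi}\,m_j\cdot\nabla\kappa_t(x)+O(t^{-3/2}).
\]
Insert these formulas in \eqref{eq:three}, and use $\w=-\sum m_j\phi_j$ and $|(e^{i|x|^2/4t}-1)\varphi(x)|\les t^{-1/2}$. We obtain $\|K_t-F(t)\|_{L^1\to L^\infty}\les t^{-3/2}$. Since $|F(t)(x,y)|\les t^{-1/2}|x|^{-1}|y|^{-1}$, interpolation concludes as before.

\emph{Optimality of the weight.} Let $1<\delta<2$. Choose a smooth function $u_0>0$ on $(0,\infty)$ with $u_0=r$ near $0$ and $u_0^4=1-r^{-\delta}$ for $r\ge2$. The radial potential $V=u_0''/u_0$ is smooth and $O(r^{-2-\delta})$. Thus $\la x\ra^{\delta'}V\in L^{3/2,1}$ for all $\delta'<\delta$.

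Write the solution of $-u''+Vu=\lambda^2u$ with $u(0)=0$ and $u'(0)=1$ as $u=u_0v$. Then $(u_0^2v')'=-\lambda^2u_0^2v$ and $v(0)=1$. The quantity $\Lambda=v^2+\lambda^{-2}u_0^4(v')^2$ satisfies
\[
\Lambda'=2vv'(1-u_0^4).
\]
As $\lambda\to0$, we have $v=1+O(\lambda^2)$ and $\Lambda=1+O(\lambda^2)$ on compact intervals. Gronwall's inequality gives $\Lambda\les1$ on $[2,\infty)$. Hence $|v|\les1$ and $|v'|\les\min(\lambda,\lambda^2r)$ there. The rescaled equation shows that $v(s/\lambda)\to\cos s$ and $\lambda^{-1}v'(s/\lambda)\to-\sin s$. By dominated convergence,
\[
\Lambda(\infty)=1-c\lambda^\delta+o(\lambda^\delta),\qquad c=\int_0^\infty s^{-\delta}\sin2s\,ds>0 .
\]

The number $\Lambda(\infty)$ is the squared amplitude of $u$ at infinity. The spectral measure of the half-line operator at $E=\lambda^2$ is therefore $dE/(\pi\lambda\Lambda(\infty))$. Take a nonzero radial $f\in C_c^\infty$ with $f\ge0$. The spectral density of $P_cf$ is then
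\begin{equation}\label{eq:density}
CE^{-1/2}\big(1+cE^{\delta/2}+o(E^{\delta/2})\big),\qquad C>0,\quad E\downarrow0 .
\end{equation}

Suppose the conclusion of the theorem held for this $V$. Then $\la f,K_tf\ra=C'c_t+O(t^{-3/2})$, with $C'$ real. Subtract $C'\pi^{-1}E^{-1/2}e^{-E}\chi_{\{E>0\}}$ from the spectral density. The difference has Fourier transform $O(\la t\ra^{-3/2})$, so it is H\"older continuous of order $1/2$. It vanishes for $E<0$, hence it is $O(E^{1/2})$. This contradicts \eqref{eq:density}, because $\delta<2$.
\end{proof}

\end{document}
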